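\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Risk}{\mathcal R}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ind}{\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Estimating the coefficient distribution in high dimensional\\ regression with unknown design covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study estimation of the empirical distribution of $p$ bounded regression coefficients from $n$ observations. No sparsity is assumed, and the Gaussian design has an arbitrary unknown covariance matrix with spectrum bounded away from zero and infinity. For $p>n$, existing guarantees average over a prior on the coefficients or on the eigenvectors of the covariance. We propose a polynomial-time estimator that multiplies bias-corrected iterates of rapidly increasing depths. It is uniformly consistent whenever $\log(2+p/n)=(\log p)^{o(1)}$, and in particular when $p$ is proportional to $n$. We prove that no estimator is uniformly consistent outside this range. Once $p/n$ exceeds a fixed power of $\log p$, the minimax rate, both in Wasserstein distance and for the average absolute coefficient, is $\log\log(p/n)/\log\log p$. With known covariance the rate is $\log(p/n)/\log p$. We also show that for each $k\ge3$, the $k$th moment of the coefficients ceases to be estimable when $\log(p/n)$ reaches the order $(\log p)^{1/\lceil k/2\rceil}$.
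\end{abstract}

\section{Introduction}
A large literature deals with low-dimensional features of a high-dimensional regression vector. Under sparsity, a bias correction of the Lasso gives confidence intervals for single coefficients \cite{zhang2014,vdg2014,jm2014}. Without sparsity, the vector itself cannot be estimated consistently once the dimension $p$ exceeds the sample size $n$, but aggregate quantities such as the explained variance can be \cite{dicker2014,vg2018,kv2018,chen2024}. Many aggregate questions concern the empirical distribution of the coefficients, or equivalently the functionals $p^{-1}\sum_j\varphi(\beta_j)$. In genetics, for instance, this distribution describes the architecture of a trait \cite{zhangqi2018}, and its fourth moment is used to measure polygenicity \cite{oconnor2019}.

Much less is known about general $\varphi$ than about quadratic functionals. If the design covariance $\Sigma$ is known, debiasing turns the problem approximately into Gaussian deconvolution \cite{bz2023,cmw2023}. If $\Sigma$ is unknown and $p>n$, the matrix $\Sigma^{-1}$ needed for debiasing cannot be estimated. Functional estimation in this regime is among the open problems surveyed in \cite[Section 4.4]{maleki2026}, and the question for general $\varphi$ is posed explicitly in \cite{yan2026}.

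The closest work is that of Yan, Li and Liu \cite{yan2026}. For $p\asymp n$ they estimate every continuous functional consistently, and obtain optimal rates such as $\log\log p/\log p$ for $\varphi(x)=|x|$. Their risk is averaged over a Haar prior on the eigenvectors of $\Sigma$, in the spirit of \cite{lisur2023}. They also show that this averaging matters: without it, the parametric rate for the second moment is lost at $p=n$. Empirical Bayes methods \cite{mss2023,fan2026} instead take the coefficients to be i.i.d.\ and independent of the design, and then a sub-linear sample size suffices \cite{fan2026}. Both assumptions exclude any relation between $\beta$ and $\Sigma$. The uniform guarantees for $p>n$ that we are aware of concern quadratic functionals. The explained variance can be estimated for every well-conditioned $\Sigma$ from $p^{1-o(1)}$ observations \cite{kv2018}, and cannot be estimated from $p^{1-c}$ \cite{vg2018}.

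In this paper, we determine exactly when the coefficient distribution can be estimated uniformly over deterministic $\beta$ and $\Sigma$. The results above suggest the answer $n\ge p^{1-o(1)}$, and this is correct when $\Sigma$ is known. For unknown $\Sigma$ it is wrong. The necessary and sufficient condition is
\begin{align*}
n\ \ge\ p\,\exp\big\{-(\log p)^{o(1)}\big\}.
\end{align*}
In the proportional regime, our estimator is therefore consistent for every continuous $\varphi$ with no prior on $\Sigma$, and its Wasserstein error is a negative power of $\log p$. When $p/n$ is at least a fixed power of $\log p$, it attains the minimax rate $\log\log(p/n)/\log\log p$.

The slow rate comes from a separate threshold for each pair of moments. The third and fourth moments are lost when $\log(p/n)$ is of order $(\log p)^{1/2}$, the fifth and sixth at order $(\log p)^{1/3}$, and so on. With known covariance, each fixed moment can still be estimated when $p/n$ is a small power of $p$. Our lower bounds hold even if the noise level is known and $\Sigma$ is known to lie in an arbitrarily small fixed neighbourhood of the identity in operator norm.

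Section~\ref{Sec:Method} introduces the estimator and compares it with earlier constructions. Section~\ref{Sec:Theory} states the upper and lower bounds. The proofs are collected in Section~\ref{Sec:Proofs}, and Section~\ref{Sec:Discussion} describes what remains open.

\section{Staggered moment estimator}\label{Sec:Method}
We set up the problem and explain the main difficulty in Section~\ref{Sec:Motivation}. The estimator is defined in Section~\ref{Sec:Def} and computed in Section~\ref{Sec:Alg}. Section~\ref{Sec:Relation} relates it to existing methods.

\subsection{Motivation}\label{Sec:Motivation}
We observe $(X,Y)$ from the model
\begin{align}\label{Eqn:Model}
Y=p^{-1/2}X\beta+\varepsilon,\qquad \varepsilon\sim\mathcal N(0,\sigma^2I_n),
\end{align}
where the rows of $X\in\R^{n\times p}$ are i.i.d.\ $\mathcal N(0,\Sigma)$ and independent of $\varepsilon$. For a given constant $\kappa>1$, the parameter space is
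\begin{align*}
\Theta=\big\{(\beta,\Sigma,\sigma):\ \|\beta\|_\infty\le1,\ \ \kappa^{-1}I\preceq\Sigma\preceq\kappa I,\ \ 0\le\sigma\le1\big\}.
\end{align*}
The targets are $G_\beta=p^{-1}\sum_j\delta_{\beta_j}$, the functionals $F_\varphi(\beta)=\int\varphi\,dG_\beta$, and the moments $M_k=p^{-1}\sum_j\beta_j^k$. With $W_1$ the $1$-Wasserstein distance, the minimax risks are
\begin{align*}
\Risk_W=\inf_{\widehat G}\sup_\Theta\E\,W_1(\widehat G,G_\beta),\qquad
\Risk_\varphi=\inf_{\widehat F}\sup_\Theta\E\,|\widehat F-F_\varphi(\beta)|.
\end{align*}
We write $\Risk_{\rm abs}$ for $\varphi(x)=|x|$ and $\Risk_k$ for $\varphi(x)=x^k$. These risks are non-increasing in $n$, and $\Risk_{\rm abs}\le\Risk_W\le1$. Throughout,
\begin{align*}
\gamma=\max\{p/n,\,16\},\qquad Q=I-\kappa^{-1}\Sigma,\qquad q=1-1/(2\kappa^2),
\end{align*}
so that $0\preceq Q\preceq qI$. The symbol $\|\cdot\|$ is the Euclidean or operator norm. Positive constants $c,C$ depend only on $\kappa$, and also on $k$ when a fixed moment is considered. All results are stated for $p$ larger than such a constant.

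Suppose that we start from zero and repeatedly correct the current estimate by $\kappa^{-1}$ times the correlation of the covariates with the residual. At the population level, $m$ corrections give
\begin{align}\label{Eqn:Mu}
\mu^m=(I-Q^m)\beta,\qquad \|\mu^m-\beta\|\le q^m\sqrt p.
\end{align}
We call $m$ the depth. The vector $\mu^m$ has an unbiased estimator with variance at most $(C\gamma)^m$ per coordinate. It is tempting to estimate $M_k$ through $p^{-1}\sum_j(\mu^m_j)^k$, and this works for $k\le2$. However, \eqref{Eqn:Mu} controls only the Euclidean norm. A few coordinates of $\mu^m$ may be very large, and they can dominate the higher moments. We can remove the coordinates that stand out from the noise, but the remaining ones may still be of size $\gamma^{m/2}$. Increasing $m$ does not help, since $\gamma^{m/2}$ may grow faster than $q^m$ decays.

The remedy is to give different factors different depths. Suppose that $|\mu^{m_1}_j|\le\gamma^{Cm_1}$ for all $j$. Then replacing $\beta_j^2$ by $(\mu_j^{m_2})^2$ in $p^{-1}\sum_j(\mu_j^{m_1})^2\beta_j^2$ costs at most $3\gamma^{2Cm_1}q^{m_2}$. This is small when $m_2$ is a large multiple of $m_1\log\gamma$. Each further pair of factors multiplies the depth by another $C\log\gamma$. Averaging over $p$ coordinates controls the variance up to depth $c\log p/\log\gamma$. Thus about $\log\log p/\log\log\gamma$ moments are within reach, and our lower bound shows that this order cannot be improved.

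\subsection{Methods}\label{Sec:Def}
Take a fold of $n_0\ge m$ observations, and form $m$ disjoint batches $(X_l,Y_l)$ of size $h=\lfloor n_0/m\rfloor$. Each batch defines a correction
\begin{align*}
\Psi_l(u)=u+\frac1{\kappa h}\,X_l^T\big(\sqrt p\,Y_l-X_lu\big).
\end{align*}
The \emph{iterate of depth $m$} applies all $m$ corrections and averages over their order:
\begin{align}\label{Eqn:Iterate}
u=\frac1{m!}\sum_{\pi}\Psi_{\pi(1)}\circ\cdots\circ\Psi_{\pi(m)}(0).
\end{align}
Its variance will be measured in terms of $\Gamma=\Gamma(n_0)=200(1+p/n_0)$.

The \emph{staggered estimator} has two integer tuning parameters $r,m\ge1$. Split the sample into $4r$ folds of size $n_0=\lfloor n/(4r)\rfloor$, and set
\begin{align}\label{Eqn:Depths}
\Lambda=\Big\lceil\frac{12\log\Gamma}{\log(1/q)}\Big\rceil,\qquad m_i=m\Lambda^{i-1},\qquad R_i=\Gamma^{m_i},\qquad i=1,\ldots,r.
\end{align}
For $\nu=1,\ldots,2r$, compute two iterates $u^{(\nu)}$ and $\widetilde u^{(\nu)}$ of depth $m_{\lceil\nu/2\rceil}$, each on its own fold. One set of iterates screens the coordinates and the other estimates the moments:
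\begin{align}\label{Eqn:Mhat}
\chi_j=\prod_{\nu=1}^{2r}\ind\big\{|\widetilde u^{(\nu)}_j|\le R_{\lceil\nu/2\rceil}\big\},\qquad
\widehat M_l=\frac1p\sum_{j=1}^p\chi_j\prod_{\nu=1}^lu_j^{(\nu)},\qquad l=1,\ldots,2r.
\end{align}
Finally, with $K=2r$, let $\widehat G$ minimize
\begin{align}\label{Eqn:LP}
\sum_{l=1}^K\Big|\int x^l\,dG-\widehat M_l\Big|
\end{align}
over probability measures $G$ on the grid $[-1,1]\cap p^{-1}\mathbb Z$.

When $\gamma$ is very small, a \emph{single-depth variant} is more accurate. Let $m$ be the largest integer with $\Gamma(\lfloor n/2\rfloor)^m\le(\log p)^{0.1}$, and put $R=3(\log p)^{0.6}$ and $K=\lfloor(\log p)^{0.7}\rfloor$. Compute one iterate $\widetilde u$ of depth $m$ from half of the sample, and $K$ iterates $u^{(\nu)}$ of depth $m$ from equal folds of the other half. Set
\begin{align*}
\chi_j=\ind\{|\widetilde u_j|\le2R/3\},\qquad \widehat M_l=\frac1p\sum_{j=1}^p\chi_j\prod_{\nu=1}^l\frac{u^{(\nu)}_j}R,\qquad l=1,\ldots,K.
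\end{align*}
Solve \eqref{Eqn:LP}, multiply the atoms of the solution by $R$, and clip them to $[-1,1]$.

\subsection{Iterative algorithm}\label{Sec:Alg}
The maps $\Psi_l$ are affine, so the average in \eqref{Eqn:Iterate} can be computed by a recursion over subsets of batches, with at most $m2^m$ corrections. All depths used below are at most $\log p$, and \eqref{Eqn:LP} is a linear program. Hence Algorithm~\ref{Alg:Main} runs in polynomial time.

\begin{algorithm}[!h]
\caption{Staggered moment estimator}\label{Alg:Main}
\begin{tabbing}
\enspace Input: data $(X,Y)$, spectral bound $\kappa$, integers $r$ and $m$\\
\enspace Split the sample into $4r$ folds and compute $m_i$ and $R_i$ from \eqref{Eqn:Depths}\\
\enspace For $i=1$ to $r$, and for each of the four folds assigned to level $i$\\
\qquad Form $m_i$ batches and set $u(\emptyset)=0$\\
\qquad For nonempty $T\subset\{1,\ldots,m_i\}$ in order of size, set $u(T)=|T|^{-1}\sum_{l\in T}\Psi_l\big(u(T\setminus\{l\})\big)$\\
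\qquad Store $u(\{1,\ldots,m_i\})$\\
\enspace Output: the moments \eqref{Eqn:Mhat} and the minimizer $\widehat G$ of \eqref{Eqn:LP}
\end{tabbing}
\end{algorithm}

\subsection{Relation with existing estimators}\label{Sec:Relation}
If $\kappa^{-1}$ is replaced by $\Sigma^{-1}$, a single correction $\Psi_l$ is the usual debiasing step and leaves no bias. Replacing $\Sigma^{-1}$ by a polynomial in $\Sigma$ that is estimated without bias is the device of Kong and Valiant \cite{kv2018}, and is closely related to higher-order influence functions \cite{robins2008}. For $r=1$, our $\widehat M_2$ is an estimator of their type. Recovering a distribution from estimated moments is also standard \cite{kv2017,wuyang2020}. The new ingredient is the combination of screening with the geometric sequence of depths in \eqref{Eqn:Depths}. It is not needed in \cite{yan2026}, where a rescaled ridge estimator is already unbiased on average over the eigenvectors of $\Sigma$.

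\section{Theory}\label{Sec:Theory}
Section~\ref{Sec:Upper} bounds the error of the estimator and Section~\ref{Sec:Lower} shows that it is optimal. Individual moments are treated in Section~\ref{Sec:Moments}.

\subsection{Uniform error bounds}\label{Sec:Upper}
We begin with the error of the estimated moments.

\begin{proposition}\label{Prop:Moments}
If $n\ge4r$ and $m\Lambda^{r-1}\log\Gamma\le(\log p)/20$, then the estimators \eqref{Eqn:Mhat} satisfy
\begin{align*}
\sup_\Theta\E\,|\widehat M_l-M_l|\le Cq^{m/2}+p^{-1/4},\qquad l=1,\ldots,2r.
\end{align*}
\end{proposition}

\noindent The constant does not depend on $r$, so the number of moments may grow with $p$.

\begin{theorem}\label{Thm:Upper}
For every $n\ge1$,
\begin{align*}
\Risk_W\le C\min\Big\{\frac{\log\log\gamma}{\log\log p},\ (\log p)^{-c/\log\gamma}\Big\}.
\end{align*}
The bound is attained in polynomial time.
\end{theorem}

\noindent When $p/n$ is bounded, the error is $O((\log p)^{-c'})$ for some $c'>0$. A continuous function on $[-1,1]$ is a uniform limit of Lipschitz functions. Therefore $\int\varphi\,d\widehat G$ is uniformly consistent for $F_\varphi(\beta)$, for every continuous $\varphi$, whenever the bound tends to zero.

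\subsection{Minimax optimality}\label{Sec:Lower}
The next theorem is the main result of the paper.

\begin{theorem}\label{Thm:Lower}
There is an absolute constant $C_0$ such that, whenever $p/n\ge(\log p)^{C_0}$,
\begin{align*}
c\,\frac{\log\log(p/n)}{\log\log p}\ \le\ \Risk_{\rm abs}\ \le\ \Risk_W\ \le\ C\,\frac{\log\log(p/n)}{\log\log p}.
\end{align*}
The lower bound holds for every $\kappa>1$, and remains valid if $\sigma=1$ is known.
\end{theorem}

\noindent The proof gives $C_0=360$, which we have not tried to optimize. The restriction has no effect on the question of consistency. Indeed, if $\log\log\gamma\ge\delta\log\log p$ along a subsequence for some $\delta>0$, then eventually $p/n\ge(\log p)^{C_0}$ along it.

\begin{corollary}\label{Cor:Threshold}
Let $p\to\infty$ and let $n=n(p)$ be arbitrary. Then $\Risk_W\to0$ if and only if $\log\gamma=(\log p)^{o(1)}$. The same holds for $\Risk_{\rm abs}$.
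\end{corollary}

For comparison, we record the rate with known covariance. It follows from the classical method of \cite{lns1999,cailow2011}; see \cite{yan2026,fan2026} for related results in their models.

\begin{proposition}\label{Prop:Known}
If $n\le p$ and $\Sigma$ is given to the estimator, then the minimax risks for $G_\beta$ and for $p^{-1}\|\beta\|_1$ are both of order $\log(\gamma\log p)/\log p$.
\end{proposition}

\noindent Thus a small fixed error $\epsilon$ requires $p^{1-\Theta(\epsilon)}$ observations when $\Sigma$ is known, and $p\exp\{-(\log p)^{\Theta(\epsilon)}\}$ observations when it is not. For $n\le p=O(n)$, Proposition~\ref{Prop:Known} and Theorem~\ref{Thm:Upper} give $\Risk_W=(\log p)^{-\Theta(1)}$.

\subsection{Thresholds for individual moments}\label{Sec:Moments}

\begin{theorem}\label{Thm:Moments}
Fix $k\ge3$. For every $n\ge1$,
\begin{align*}
\Risk_k\le C\exp\Big\{-c\,\frac{\log p}{(\log\gamma)^{\lceil k/2\rceil}}\Big\}.
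\end{align*}
Conversely, if $(\log\gamma)^{\lceil k/2\rceil}\ge C\log p$, then $\Risk_k\ge c$, even if $\sigma=1$ is known.
\end{theorem}

\noindent In the proportional regime every fixed moment is estimable at a polynomial rate, uniformly in $\Sigma$. At $n=p\exp(-C\sqrt{\log p})$, on the other hand, Proposition~\ref{Prop:Moments} with $r=1$ still gives consistent estimators of the mean and variance of the coefficients, while no such estimator exists for the third or fourth moment.

\section{Proofs}\label{Sec:Proofs}
We use the following classical facts. The approximation theorems can be found in \cite{dl1993}.

\begin{itemize}
\item[(F1)] If $P(x)=\sum_{l\le K}a_lx^l$ is bounded by $1$ on $[-1,1]$, Bernstein's growth estimate gives $|P(z)|\le(|z|+\sqrt{1+|z|^2})^K\le e^{K|z|}$ for complex $z$. Cauchy's formula on the circles of radius $1$ and $1/K$ yields $|a_l|\le\min\{e^K,eK^l\}$.

\item[(F2)] By Jackson's theorem, a $1$-Lipschitz function on $[-1,1]$ is within $C/K$ of a polynomial of degree $K$. Rounding to the grid changes the $l$th moment of a measure by at most $l/p$. With (F1), this shows that the minimizer of \eqref{Eqn:LP} satisfies, for every probability measure $G$ on $[-1,1]$,
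\begin{align*}
W_1(\widehat G,G)\le\frac CK+Ce^K\Big(\sum_{l\le K}\Big|\widehat M_l-\int x^l\,dG\Big|+\frac{K^2}p\Big).
\end{align*}

\item[(F3)] For every $K\ge1$ there are finitely supported probability measures $\pi_0,\pi_1$ on $[-1/2,1/2]$ with the same first $K$ moments and $\int|x|\,d(\pi_0-\pi_1)\ge c/K$. This is the dual form of Bernstein's theorem on the approximation of $|x|$ \cite{lns1999,cailow2011}.

\item[(F4)] Let $\nu_0,\nu_1$ be probability measures on the ball of radius $\rho$ in $\R^n$, with the same moments up to total degree $D$. Then
\begin{align*}
\TV^2\big(\nu_0*\mathcal N(0,I),\,\nu_1*\mathcal N(0,I)\big)\le\frac14\iint e^{\langle x,x'\rangle}\,d(\nu_0-\nu_1)^{\otimes2}\le\sum_{l>D}\frac{\rho^{2l}}{l!}.
\end{align*}
The first step is the Cauchy--Schwarz inequality under $\mathcal N(0,I)$; compare \cite{cailow2011,wuyang2020}.

\item[(F5)] Consider two priors, and numbers $F_0,F_1$. Suppose that under prior $h\in\{0,1\}$, with probability $1-o(1)$, the parameter lies in $\Theta$ and $|F_\varphi(\beta)-F_h|\le\epsilon$. If the two marginal laws of the data are at total variation distance $o(1)$, then $\Risk_\varphi\ge(|F_0-F_1|-2\epsilon)/5$ for large $p$. This follows by comparing an estimator with $(F_0+F_1)/2$.
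\end{itemize}

\subsection{Proof of Proposition~\ref{Prop:Moments}}
The properties of the iterates that we need are contained in the following lemma, proved in Section~\ref{Sec:PfIterate}.

\begin{lemma}\label{Lem:Iterate}
Let $1\le m\le\min\{n_0,\sqrt p/8\}$. The iterate \eqref{Eqn:Iterate} satisfies $\E u=\mu^m$ and $\|\Cov(u)\|\le\Gamma^m$. If moreover $\Gamma^m\le(\log p)^{0.1}$, then $\|u-\mu^m\|_\infty\le(\log p)^{0.6}$ with probability at least $1-1/p$.
\end{lemma}

We also need a variance bound. Let $u^{(1)},\ldots,u^{(l)}$ be independent random vectors with means $\mu^{(\nu)}$ and covariances $V_\nu$. Their coordinatewise product has second moment matrix $\bigodot_\nu(\mu^{(\nu)}\mu^{(\nu)T}+V_\nu)$, where $\odot$ is the Hadamard product. Expand this product, remove the term containing no $V_\nu$, and use $\|A\odot B\|\le\|A\|\|B\|$. For any fixed $\chi\in\{0,1\}^p$ we obtain
\begin{align}\label{Eqn:Var}
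\Var\Big(\sum_j\chi_j\prod_{\nu\le l}u^{(\nu)}_j\Big)\le\sum_j\chi_j\prod_{\nu\le l}\big\{(\mu^{(\nu)}_j)^2+\|V_\nu\|\big\}.
\end{align}

The assumption of the proposition says that $R_r\le p^{1/20}$. It implies $n_0\ge p^{19/20}$ and $m_r\le\log p$, so Lemma~\ref{Lem:Iterate} applies at every level, with covariance bound $R_i\ge200$. Write $\mu_{ij}=\mu_j^{m_i}$ and $\chi_j=\prod_i\chi_{ij}$, where $\chi_{ij}$ is the product of the two indicators of level $i$. Different levels are independent. Since $\|\mu^{m_i}\|^2\le p$, Markov's inequality gives
\begin{align}\label{Eqn:Dropped}
\frac1p\sum_j\Pp(\chi_{ij}=0)\le\frac{2(1+R_i)}{R_i^2}\le\frac4{R_i}.
\end{align}
If $|\mu_{ij}|>2R_i$, Chebyshev's inequality gives $\E\chi_{ij}\le(4R_i/\mu_{ij}^2)^2$. Treating this case and its complement separately, we find that for every $j$,
\begin{align}\label{Eqn:Kept}
\E\chi_{ij}\,(\mu_{ij}^2+R_i)^2\le25R_i^4\le R_i^5,\qquad \E\chi_{ij}\,\mu_{ij}^2\le5R_i^2\le R_i^3.
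\end{align}

Fix $l$, and let $e_i\in\{0,1,2\}$ be the number of factors of level $i$ in $\widehat M_l$. If $e_i>0$, then $e_{i'}=2$ for all $i'<i$. Since $|\beta_j|\le1$, telescoping gives
\begin{align*}
\Big|\chi_j\prod_i\mu_{ij}^{e_i}-\beta_j^l\Big|\le(1-\chi_j)+\sum_i\big|\mu_{ij}^{e_i}-\beta_j^{e_i}\big|\prod_{i'<i}\chi_{i'j}\,\mu_{i'j}^2.
\end{align*}
We have $|\mu_{ij}^{e_i}-\beta_j^{e_i}|\le2|\mu_{ij}-\beta_j|+|\mu_{ij}-\beta_j|^2$, whose average over $j$ is at most $3q^{m_i}$ by \eqref{Eqn:Mu}. Also $\Lambda\ge2$, and \eqref{Eqn:Depths} gives $\prod_{i'<i}R_{i'}^3\le\Gamma^{6m_i/\Lambda}\le q^{-m_i/2}$. Combining these bounds with \eqref{Eqn:Dropped} and \eqref{Eqn:Kept},
\begin{align*}
\E\,\big|\E(\widehat M_l\mid\chi)-M_l\big|\le\sum_i\big(4R_i^{-1}+3q^{m_i/2}\big)\le Cq^{m/2}.
\end{align*}
Finally, \eqref{Eqn:Var} and \eqref{Eqn:Kept} give $\E\,\Var(\widehat M_l\mid\chi)\le p^{-1}\prod_iR_i^5\le p^{-1}R_r^{10}\le p^{-1/2}$. \qed

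\subsection{Proof of Theorem~\ref{Thm:Upper}}
We first prove the second bound, with the single-depth variant. If $n=1$ or $m=0$, then $\log\gamma\ge c\log\log p$ and the bound is trivial. Otherwise $\gamma\le\log p$ and $c\log\log p/\log\gamma\le m\le\log\log p$. Write $\mu=\mu^m$, and condition on a value of $\widetilde u$ with $\|\widetilde u-\mu\|_\infty\le R/3$. By Lemma~\ref{Lem:Iterate}, the other values contribute at most $2/p$ to the risk.

Now $|\mu_j|\le R$ if $\chi_j=1$, and $|\mu_j|\ge R/3\ge2$ if $\chi_j=0$. In both cases $|\chi_j\mu_j-\beta_j|\le|\mu_j-\beta_j|$. The empirical distribution of $(\chi_j\mu_j)_j$ is therefore within $q^m$ of $G_\beta$ in $W_1$. The statistic $\widehat M_l$ is unbiased for the $l$th moment of $(\chi_j\mu_j/R)_j$. The $K$ small folds have $\Gamma\le(\log p)^2$, so by \eqref{Eqn:Var} the variance of $\widehat M_l$ is at most $p^{-1}\{1+(\log p)^{2m}\}^K\le p^{-1/2}$. By (F2), the risk is at most
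\begin{align*}
q^m+CR\big(K^{-1}+Ke^Kp^{-1/4}\big)+2/p\le q^m+C(\log p)^{-0.1}\le C(\log p)^{-c/\log\gamma}.
\end{align*}

If $\gamma\le\log\log p$, this also proves the first bound. Otherwise use the staggered estimator with $r=\lfloor c_1\log\log p/\log\log\gamma\rfloor$ and $m=\lceil6r/\log(1/q)\rceil$, where $c_1\le1/2$ is a small constant. The bound is trivial if $r=0$. If $r\ge1$, then $n\ge\sqrt p$ and $r\le\gamma$, so $\log\Gamma$ and $\Lambda$ are at most $C\log\gamma$. As $\log\gamma>2$,
\begin{align*}
m\Lambda^{r-1}\log\Gamma\le(\log\gamma)^{Cr}\le(\log p)^{Cc_1}\le(\log p)/20
\end{align*}
when $c_1$ is small enough. Proposition~\ref{Prop:Moments} and (F2) bound the risk by $C/r+Cre^{2r}(e^{-3r}+p^{-1/4})\le C/r$. \qed

\subsection{Proof of Theorem~\ref{Thm:Lower}}\label{Sec:PfLower}
The upper bound is Theorem~\ref{Thm:Upper}. For the lower bound we may assume $n\ge\sqrt p$. Indeed, the risk is monotone in $n$, and the claimed bound is already a constant at $n=\lceil\sqrt p\rceil$. So let $(\log p)^{360}\le\gamma=p/n\le\sqrt p$, and define
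\begin{align}\label{Eqn:Params}
a=\min\Big\{\frac12,\,1-\kappa^{-1/2}\Big\},\quad
\lambda=\Big\lfloor\frac{\log\gamma}{48\log(1/a)}\Big\rfloor,\quad
N=\Big\lceil\frac{3\log p}{\log\gamma}\Big\rceil,\quad
r=\Big\lceil\frac{\log N}{\log\lambda}\Big\rceil.
\end{align}
For large $p$ we have $\lambda\ge\sqrt{\log\gamma}$, $6\le N\le(\log p)/2$, and $1\le r\le3\log\log p/\log\log\gamma$. We shall prove that if $\varphi$ is $1$-Lipschitz on $[-1,1]$ with $\varphi(0)=0$, and $\pi_0,\pi_1$ are finitely supported probability measures on $[-1/2,1/2]$ with the same first $2r$ moments, then
\begin{align}\label{Eqn:Key}
\Risk_\varphi\ge c\,\Big|\int\varphi\,d(\pi_0-\pi_1)\Big|-\frac C{\log p},
\end{align}
even when $\sigma=1$. The theorem then follows from (F3).

The construction mirrors the estimator. Each coefficient $b$ has $r$ successive approximations $t_0,\ldots,t_{r-1}$. Each approximation equals $b$, except for rare large errors that erase its moments of order three and higher. The design then shows these approximations at rapidly increasing noise levels, and hides $b$ itself. The first half of this plan is the following lemma, proved in Section~\ref{Sec:PfTails}. Small signed corrections are also used to match moments in \cite{dks2017}.

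\begin{lemma}\label{Lem:Tails}
Let $\pi_0,\pi_1$ be as above, let $D\ge3$ be an integer, and let $R_0,\ldots,R_{r-1}>0$ satisfy $f:=\sum_{i<r}(D/R_i)^3\le1/2$. There are laws $\nu_0,\nu_1$ for a vector $(b,t_0,\ldots,t_{r-1})$ with $|b|\le1/2$ and $|t_i|\le R_i$ such that:
\begin{itemize}
\item[(i)] all moments of $(t_0,\ldots,t_{r-1})$ of total degree at most $D$ agree under $\nu_0$ and $\nu_1$;
\item[(ii)] $\E(t_i-b)^2\le16D^3/R_i$ under both laws;
\item[(iii)] the law of $b$ under $\nu_h$ is within $2f$ of $\pi_h$ in total variation.
\end{itemize}
\end{lemma}

We apply it with $D=\lceil2\log_2p\rceil$ and the scales
\begin{align*}
N_i=\lambda^i\ \ (0\le i<r),\qquad N_r=N,\qquad R_i=\gamma^{N_i/12}\ \ (0\le i\le r).
\end{align*}
These $R_i$ replace the ones in \eqref{Eqn:Depths} for the present proof. Since $N_{i-1}<N_i\le\lambda N_{i-1}$,
\begin{align}\label{Eqn:Scales}
R_i\ge R_0\ge(\log p)^{30},\qquad a^{-2N_i}\le R_{i-1}^{1/2},\qquad i=1,\ldots,r.
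\end{align}
Put $\eta=(\log p)^{-4}$. We now define a prior on $(\beta,\Sigma)$ for each $h\in\{0,1\}$. All $o(1)$ terms below are uniform in $n,\pi_0,\pi_1$ and $\varphi$.

\paragraph{Step 1: the design.}
Form $L=2N$ blocks of $d=\lfloor p/L\rfloor$ covariates. Any remaining covariates are independent standard Gaussians with zero coefficients, and play no further role. Let $A_1,\ldots,A_L$ be $n\times d$ standard Gaussian matrices and $O_1,\ldots,O_{L-1}$ be $d\times d$ Haar orthogonal matrices, all independent. Block $m$ of the design is
\begin{align*}
X_m=A_m-aB_m,\qquad B_m=A_{m+1}O_m^T\ \ (m<L),\qquad B_L=0.
\end{align*}
Given the $O_m$, the rows of $X$ are i.i.d.\ Gaussian. Their covariance $\Sigma$ has spectrum in $[(1-a)^2,(1+a)^2]\subset[\kappa^{-1},\kappa]$. For $m\le\ell$ write $O_{m,\ell}=O_m\cdots O_{\ell-1}$ and $O_{\ell,m}=O_{m,\ell}^T$, with $O_{\ell,\ell}=I$. Then $B_mO_{m,\ell}=A_{m+1}O_{m+1,\ell}$ for all $m<L$ and all $\ell$, so that
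\begin{align}\label{Eqn:Telescope}
\sum_{m=m_0}^La^{m-m_0}X_mO_{m,\ell}=A_{m_0}O_{m_0,\ell}.
\end{align}

\paragraph{Step 2: the coefficients.}
Let $d_0=\lfloor d/2\rfloor$. For each block $\ell>N$ and each $j\le d_0$, draw $(b,t_0,\ldots,t_{r-1})$ from $\nu_h$, independently of everything else. Collect the draws into vectors $b_\ell,t_{\ell,i}\in\R^{d_0}$, put $t_{\ell,r}=b_\ell$, and define
\begin{align*}
w_{\ell,i}=a^{-N_i}(t_{\ell,i}-t_{\ell,i-1}),\qquad S_\ell=\big(d^{-1}\langle w_{\ell,i},w_{\ell,i'}\rangle\big)_{1\le i,i'\le r}.
\end{align*}
By Lemma~\ref{Lem:Tails}(ii) and \eqref{Eqn:Scales}, $\E\,\tr S_\ell\le64rD^3R_0^{-1/2}\le C(\log p)^{-11}$. By Markov's inequality, the event $\mathcal A=\{\max_\ell\tr S_\ell\le\eta^2/2\}$ has probability $1-o(1)$. Off $\mathcal A$, we replace all $w_{\ell,i}$ and $S_\ell$ by zero in the definitions that follow.

We use the other $d-d_0$ coordinates to give these vectors a fixed Gram matrix. Choose $f_1,\ldots,f_r\in\R^{d-d_0}$ with disjoint supports, $\|f_i\|^2=d$ and $\|f_i\|_\infty\le2\sqrt r$. Let $C_\ell$ be the upper triangular Cholesky factor with $C_\ell^TC_\ell=\eta^2I-S_\ell$, and set
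\begin{align*}
z_{\ell,i}=\sum_{i'\le i}(C_\ell)_{i'i}\,f_{i'},\qquad v_{\ell,i}=(w_{\ell,i},\,z_{\ell,i})\in\R^d,\qquad i=1,\ldots,r.
\end{align*}
The vectors $v_{\ell,1},\ldots,v_{\ell,r}$ are orthogonal and have length $\eta\sqrt d$. Also put $v_{\ell,0}=(t_{\ell,0},0)$. Block $m$ of the coefficient vector is
\begin{align}\label{Eqn:Beta}
\beta^{[m]}=\ind\{m>N\}\,v_{m,0}+\sum_{\ell>N}\sum_{i=1}^r\ind\{m\ge\ell-N_i\}\,a^{m-\ell+N_i}\,O_{m,\ell}\,v_{\ell,i}.
\end{align}
By \eqref{Eqn:Telescope}, the response with $\sigma=1$ is
\begin{align}\label{Eqn:Response}
Y=p^{-1/2}\sum_{\ell>N}\Big\{X_\ell v_{\ell,0}+\sum_{i=1}^rA_{\ell-N_i}O_{\ell-N_i,\ell}\,v_{\ell,i}\Big\}+\varepsilon.
\end{align}

\paragraph{Step 3: the value of the functional.}
Let $\beta^\circ$ equal $(b_m,0)$ in the blocks $m>N$, and zero elsewhere. On $\mathcal A$, for $m>N$, the vector $v_{m,0}$ and the terms of \eqref{Eqn:Beta} with $\ell=m$ add up to $(b_m,\sum_ia^{N_i}z_{m,i})$. Here $\|z_{m,i}\|_\infty\le2\eta\sqrt r$. Given the $v_{\ell,i}$, each term with $\ell\ne m$ is uniform on a sphere of radius at most $\eta\sqrt d$. With probability $1-o(1)$, all entries of all these terms are at most $3\eta\sqrt{\log p}$ in absolute value. In that case
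\begin{align*}
\|\beta-\beta^\circ\|_\infty\le2\eta r^{3/2}+3Nr\eta\sqrt{\log p}\le1/\log p,
\end{align*}
and in particular $(\beta,\Sigma,1)\in\Theta$. Let $\alpha=Nd_0/p\ge1/5$. Chebyshev's inequality and Lemma~\ref{Lem:Tails}(iii) now give, with probability $1-o(1)$,
\begin{align*}
\Big|F_\varphi(\beta)-\alpha\int\varphi\,d\pi_h\Big|\le2/\log p.
\end{align*}
By (F5), inequality \eqref{Eqn:Key} follows once the two laws of $(X,Y)$ are shown to be at total variation distance $o(1)$. We prove this for the more informative observation $(\mathcal G,Y)$, where $\mathcal G=(A_m,B_m)_{m\le L}$.

\paragraph{Step 4: attenuation along the blocks.}
The matrices in $\mathcal G$ reveal each $O_m$ only on a subspace of dimension $n\ll d$. The next lemma, proved in Section~\ref{Sec:PfTransport}, says that the rest of $O_m$ acts as fresh noise. Define
\begin{align*}
J_m=A_mB_m^T(B_mB_m^T)^{-1},\qquad m<L.
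\end{align*}

\begin{lemma}\label{Lem:Transport}
Let $s=Lr$ and $d\ge8(n+s)$. Let $\Phi_1,\ldots,\Phi_L$ be fixed $d\times r$ matrices with orthonormal columns. There are random $n\times r$ matrices $\Xi_{m,\ell}$, whose joint law with $\mathcal G$ does not depend on the $\Phi_\ell$, such that the laws of
\begin{align*}
\big(\mathcal G,\ (A_mO_{m,\ell}\Phi_\ell)_{m<\ell}\big)\qquad\text{and}\qquad
\big(\mathcal G,\ (J_m\cdots J_{\ell-1}A_\ell\Phi_\ell+\Xi_{m,\ell})_{m<\ell}\big)
\end{align*}
are within $CLs\sqrt{n/d}$ in total variation.
\end{lemma}

Apply the lemma conditionally on the draws of Step 2. For $\ell>N$ take $\Phi_\ell$ to have columns $v_{\ell,i}/(\eta\sqrt d)$, and for $\ell\le N$ choose it arbitrarily. The error is at most $C(\log p)^{7/2}\gamma^{-1/2}=o(1)$. We may therefore replace \eqref{Eqn:Response} by
\begin{align}\label{Eqn:Surrogate}
Y=\sum_{\ell>N}\sum_{i=0}^rT_{\ell,i}\,v_{\ell,i}+\xi+\varepsilon,
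\end{align}
where $T_{\ell,0}=p^{-1/2}X_\ell$ and $T_{\ell,i}=p^{-1/2}J_{\ell-N_i}\cdots J_{\ell-1}A_\ell$ for $i\ge1$. The vector $\xi$ is a fixed linear combination of columns of the $\Xi_{m,\ell}$. Hence $(\mathcal G,\xi)$ is independent of the draws and of $\varepsilon$, and has the same law for $h=0$ and $h=1$.

Given $B_m$, the matrix $J_m$ is an $n\times n$ standard Gaussian matrix multiplied by $(B_mB_m^T)^{-1/2}$, and $B_mB_m^T=A_{m+1}A_{m+1}^T$. Recall that $n\ge\sqrt p$. By the usual bounds for Gaussian matrices, with probability $1-o(1)$ the following hold for all $m$: $\|J_m\|\le6\sqrt{n/d}\le\gamma^{-1/3}$, $\|A_m\|\le2\sqrt d\le\sqrt p$, and the columns of $X_m$ have length at most $2\sqrt n$. On this event,
\begin{align}\label{Eqn:Attenuation}
\text{the columns of $T_{\ell,0}$ have length at most }R_0^{-4},\qquad \|T_{\ell,i}\|\le R_i^{-4}\quad(1\le i\le r).
\end{align}
From now on we fix a value of $(\mathcal G,\xi)$ satisfying \eqref{Eqn:Attenuation}.

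\paragraph{Step 5: moment matching.}
Because of the noise $\varepsilon$, changing the sum in \eqref{Eqn:Surrogate} by a vector $\Delta$ that depends on the draws costs at most $\E\min\{1,\|\Delta\|\}$ in total variation. We make three such changes.

First, delete the terms with $i=r$. Since $R_r^{-4}\le1/p$, their total length is at most $N\eta\sqrt d/p=o(1)$.

Second, make the vectors $z_{\ell,i}$ with $1\le i<r$ deterministic. The vector $z_{\ell,i}$ depends only on the leading $i\times i$ block of $S_\ell$. Let $\overline z_i$ be its value when that block is replaced by its expectation, computed before the modification off $\mathcal A$. By Lemma~\ref{Lem:Tails}(i), $\overline z_i$ is the same for $h=0$ and $h=1$. Each entry of the block is $d^{-1}$ times a sum of $d_0$ independent terms bounded by $(2a^{-N_i}R_i)^2\le4R_i^{5/2}$. Its standard deviation is thus at most $4R_i^{5/2}/\sqrt d$.

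On the convex set of matrices with spectrum in $[\eta^2/2,\eta^2]$, the Cholesky factor is $(2/\eta)$-Lipschitz in Frobenius norm. To see this, differentiate $\Omega=U^TU$ to get $U^{-T}\dot\Omega U^{-1}=\dot UU^{-1}+(\dot UU^{-1})^T$. Since $\dot UU^{-1}$ is triangular, $\|\dot U\|_F\le\|U\|\|U^{-1}\|^2\|\dot\Omega\|_F$. Consequently $\E\ind_{\mathcal A}\|z_{\ell,i}-\overline z_i\|\le8rR_i^{5/2}/\eta$. By \eqref{Eqn:Attenuation}, replacing every $z_{\ell,i}$ by $\overline z_i$ costs at most $\Pp(\mathcal A^c)+8Nr^2R_0^{-3/2}/\eta=o(1)$.

Third, restore the original $w_{\ell,i}$, $i<r$, off $\mathcal A$. This costs at most $\Pp(\mathcal A^c)=o(1)$.

After these changes,
\begin{align*}
Y=y_0+\sum_{\ell>N}\sum_{j\le d_0}x_{\ell,j}+\varepsilon,
\end{align*}
where $y_0$ is a fixed vector that does not depend on $h$. The vector $x_{\ell,j}$ is a fixed linear function of the variables $(t_0,\ldots,t_{r-1})$ drawn for the pair $(\ell,j)$. The $x_{\ell,j}$ are independent, and their moments up to degree $D$ do not depend on $h$. By \eqref{Eqn:Scales} and \eqref{Eqn:Attenuation},
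\begin{align*}
\|x_{\ell,j}\|\le\sum_{i<r}2R_i^{5/4}R_i^{-4}\le1/2.
\end{align*}
Switch the $x_{\ell,j}$ from $h=0$ to $h=1$ one at a time. By (F4), each switch costs at most $2^{-D}\le p^{-2}$, and there are at most $p$ switches. This proves \eqref{Eqn:Key}. \qed

\subsection{Proof of Theorem~\ref{Thm:Moments}}
For the upper bound, take $r=\lceil k/2\rceil$ and $m=\lfloor\log p/(20\Lambda^{r-1}\log\Gamma)\rfloor$ in Proposition~\ref{Prop:Moments}. Both $\Lambda$ and $\log\Gamma$ are at most $C\log\gamma$, which gives the claim. If $n<4r$ or $m=0$, the claim is trivial.

For the lower bound we may again assume $n\ge\sqrt p$, because the hypothesis holds at $n=\lceil\sqrt p\rceil$ for large $p$. The hypothesis implies $\gamma\ge(\log p)^{360}$. If its constant is large enough, it also implies $\lambda^{\lceil k/2\rceil-1}\ge N$ in \eqref{Eqn:Params}. The integer $r$ defined there then satisfies $2r\le2\lceil k/2\rceil-2\le k-1$. Let $\pi_0$ and $\pi_1$ be the positive and negative parts of
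\begin{align*}
2^{1-k}\sum_{l=0}^k(-1)^l\binom kl\,\delta_{l/k-1/2}.
\end{align*}
These probability measures share their first $k-1$ moments, and their $k$th moments differ by $2^{1-k}k!/k^k$. Apply \eqref{Eqn:Key} with $\varphi(x)=x^k/k$. \qed

\subsection{Proof of Proposition~\ref{Prop:Known}}
Let $K=\lfloor c\log p/\log(\gamma\log p)\rfloor$ with $c$ small. The upper bound is trivial if $K=0$. Otherwise split the sample into $K$ folds of size $n_0$, and compute $\sqrt p\,\Sigma^{-1}X^TY/n_0$ on each fold. These vectors have mean $\beta$ and covariance at most $C\gamma K\cdot I$. By \eqref{Eqn:Var}, their products estimate $M_1,\ldots,M_K$ without bias and with variance at most $p^{-1}(C\gamma K)^K\le p^{-1/2}$. Then (F2) gives risk at most $C/K$.

For the lower bound, assume $n\ge\sqrt p$ as before, and take $\Sigma=I$ and $\sigma=1$. Draw the $\beta_j$ independently from the priors in (F3) with $D=\lceil8\log p/\log(\gamma\log p)\rceil$ matched moments. With probability $1-o(1)$, all columns of $p^{-1/2}X$ have squared length at most $\rho^2=32/\gamma$. For large $p$ we have $e\rho^2/D\le(\gamma\log p)^{-1/2}$. By (F4), switching the prior of one coordinate costs at most $2p^{-2}$ in total variation. The functional concentrates at scale $p^{-1/2}$, so (F5) gives risk at least $c/D$. \qed

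\subsection{Proof of Lemma~\ref{Lem:Iterate}}\label{Sec:PfIterate}
Append the standardized noise to each row of $X$. The extended rows are Gaussian in $\R^{p+1}$ with covariance $S=\mathrm{diag}(\Sigma,1)$. Let $\widehat S_l$ be their sample second moment matrix in batch $l$, and let $\Pi=\mathrm{diag}(I_p,0)$. The correction $\Psi_l$ multiplies the vector $(\beta-u,\sigma\sqrt p)$ by
\begin{align*}
I-\kappa^{-1}\Pi\widehat S_l=\overline Q-\xi_l,\qquad \overline Q=\mathrm{diag}(Q,1),\qquad \xi_l=\kappa^{-1}\Pi(\widehat S_l-S).
\end{align*}
The initial vector $\delta=(\beta,\sigma\sqrt p)$ has $\|\delta\|^2\le2p$. The $\xi_l$ are independent and centered, so $\E u=\mu^m$.

\paragraph{Covariance.}
Fix a unit vector $x\in\R^p$, extended by a zero. Expanding the products gives $x^T(u-\mu^m)=\sum_{T\ne\emptyset}\pm f_T$, where $T$ ranges over sets of batches. For $|T|=t$, the variable $f_T$ is an average of words
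\begin{align*}
f_{\pi,g}=x^T\overline Q^{g_0}\xi_{\pi(1)}\overline Q^{g_1}\cdots\xi_{\pi(t)}\overline Q^{g_t}\delta.
\end{align*}
In this average, $\pi$ is a uniform ordering of $T$, independent of the exponents $g$. Variables $f_T$ with different $T$ are orthogonal.

Consider $\E f_{\pi,g}f_{\pi',g'}$ for two words on the same $T$. The identity
\begin{align*}
\E(\widehat S_l-S)_{ij}(\widehat S_l-S)_{i'j'}=h^{-1}(S_{ii'}S_{jj'}+S_{ij'}S_{ji'})
\end{align*}
writes it as $h^{-t}$ times a sum of $2^t$ terms. In each term, the two indices of $\xi_l$ in the first word are joined to its two indices in the second word. The term factors into two bilinear forms, which join the end vectors $x,x,\delta,\delta$, and a number of traces. Since $\|S\|\le\kappa$, the bilinear forms contribute at most $2p$ together, and each trace contributes at most $p+1$.

Call a pair of consecutive batches in a word a link. Each word has $t-1$ links, and a trace passes alternately through links of the two words. If it uses only one link of the first word, that unordered pair is also a link of the second word. So if exactly $b$ links of $\pi$ are not links of $\pi'$, there are at most $(t-1-b)+b/2$ traces. Such a $\pi'$ is obtained by cutting $\pi$ at $b$ links and then ordering and orienting the pieces. There are at most $\binom{t-1}b(b+1)!\,2^{b+1}\le2(4t)^b$ choices. Since $4t\le\sqrt p/2$,
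\begin{align*}
\E f_T^2\le\frac1{t!}\Big(\frac2h\Big)^t\,2p\,(p+1)^{t-1}\sum_{b\ge0}2\Big(\frac{4t}{\sqrt p}\Big)^b\le\frac8{t!}\Big(\frac{4p}h\Big)^t.
\end{align*}
Now use $h\ge n_0/(2m)$ and $m^t/t!\le e^m$, and sum over $T$:
\begin{align*}
\Var(x^Tu)\le8e^m\sum_t\binom mt\Big(\frac{8p}{n_0}\Big)^t=8e^m\Big(1+\frac{8p}{n_0}\Big)^m\le\Gamma^m.
\end{align*}

\paragraph{Tails.}
Suppose that $\Gamma^m\le(\log p)^{0.1}$. Then $m\le\log\log p$ and $h\ge p/\log p$. Write $\widehat S_l=h^{-1}S^{1/2}Z_l^TZ_lS^{1/2}$ with standard Gaussian matrices $Z_l$. A coordinate $f=u_j$ is a polynomial of degree at most $2m$ in their entries. Its Hermite expansion gives $\E\|\nabla f\|^2\le2m\Var(f)\le2m\Gamma^m$.

We use the Gaussian inequality $\|g-\E g\|_{L^s}\le C\sqrt s\,\big\|\|\nabla g\|\big\|_{L^s}$, valid for $s\ge2$ and locally Lipschitz $g$. As in \cite{aw2015}, apply it first to $f$ and then to $\|\nabla f\|$:
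\begin{align*}
\|f-\E f\|_{L^s}\le C\sqrt{sm\Gamma^m}+Cs\,\big\|\|\nabla^2f\|\big\|_{L^s}.
\end{align*}
Let $\zeta=1+\max_l\|Z_l\|/\sqrt h$. Each factor $I-\kappa^{-1}\Pi\widehat S_l$ has norm at most $\zeta^2$. Its first two derivatives in a unit direction have norms at most $2\zeta/\sqrt h$ and $2/h$. Hence $\|\nabla^2f\|\le4m^2\zeta^{2m}\sqrt{2p}/h$.

Take $s=\lceil2\log p\rceil$. Then $\|\zeta\|_{L^{2ms}}\le C(1+\sqrt{p/h}+\sqrt{ms/h})\le\log p$, so the Hessian term is $p^{-1/2+o(1)}$. Thus $\|f-\E f\|_{L^s}\le(\log p)^{0.6}/e$ for large $p$. Markov's inequality and a union bound over $j$ finish the proof. \qed

\subsection{Proof of Lemma~\ref{Lem:Tails}}\label{Sec:PfTails}
Put $\epsilon_i=(D/R_i)^3$, and note that $R_i\ge D$. Fix $|b|\le1/2$. Equip the polynomials $P(t)=\sum_{l\le D}a_lt^l$ with the supremum norm on $[-R_i,R_i]$. By (F1), the linear functional $P\mapsto-\sum_{l\ge3}a_lb^l$ has norm at most $e\sum_{l\ge3}\{D/(2R_i)\}^l\le\epsilon_i$. By the Hahn--Banach and Riesz theorems, it is represented by a signed measure on $[-R_i,R_i]$ of variation norm at most $\epsilon_i$. Adding $\delta_b$ gives a signed measure $\tau_{i,b}$ with
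\begin{align*}
\int t^l\,d\tau_{i,b}=b^l\quad(l=0,1,2),\qquad \int t^l\,d\tau_{i,b}=0\quad(3\le l\le D).
\end{align*}
Define a signed measure for $(b,t_0,\ldots,t_{r-1})$ by the finite sum
\begin{align*}
\Delta=\sum_b(\pi_0-\pi_1)(\{b\})\ \delta_b\otimes\tau_{0,b}\otimes\cdots\otimes\tau_{r-1,b}.
\end{align*}
Under $\bigotimes_i\tau_{i,b}$, a monomial in $t$ of total degree at most $D$ integrates either to zero or to $b^l$ with $l\le2r$, and which case occurs does not depend on $b$. Its integral under $\Delta$ is therefore zero.

Let $\overline\pi_h$ be the law of $(b,b,\ldots,b)$ with $b\sim\pi_h$, and write $\Delta=\overline\pi_0-\overline\pi_1+E$. The signed measure $E$ has total mass zero, and variation norm at most $2\{\prod_i(1+\epsilon_i)-1\}\le4f$. Its positive and negative parts thus have a common mass $\omega\le2f$. Set
\begin{align*}
\nu_0=\frac{\overline\pi_0+E^+}{1+\omega},\qquad \nu_1=\frac{\overline\pi_1+E^-}{1+\omega}.
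\end{align*}
These are probability measures with $\nu_0-\nu_1=\Delta/(1+\omega)$. This proves (i), and (iii) is immediate. Finally,
\begin{align*}
\nu_h(t_i\ne b)\le|E|(t_i\ne b)\le2\epsilon_i\prod_{i'\ne i}(1+\epsilon_{i'})\le4\epsilon_i.
\end{align*}
Since $|t_i-b|\le2R_i$, this gives (ii). \qed

\subsection{Proof of Lemma~\ref{Lem:Transport}}\label{Sec:PfTransport}
We reveal the blocks in the order $L,L-1,\ldots,1$. The conditioning of a Haar matrix on its action on a subspace is familiar from the analysis of message passing algorithms \cite{rsf2019}. Let
\begin{align*}
V_m=[\,\Phi_m,\ O_{m,m+1}\Phi_{m+1},\ \ldots,\ O_{m,L}\Phi_L\,],\qquad U_m=A_mV_m.
\end{align*}
Then $U_m=[A_m\Phi_m,\ A_mO_mV_{m+1}]$. Fix $m<L$ and write $V=V_{m+1}$, which has $s'\le s$ columns. Let $P$ and $P'$ be the projections onto the row spaces of $A_{m+1}$ and $B_m$, and let $d'=d-n$.

Condition on $(A_\ell,O_\ell)_{\ell>m}$ and on $(A_m,B_m)$. Then $O_mP=B_m^T(B_mB_m^T)^{-1}A_{m+1}$ is known, and $O_m$ is a uniformly distributed isometry from the kernel of $P$ to the kernel of $P'$. Taking polar decompositions of $A_m(I-P')$ and $(I-P)V$, we see that $A_mO_mV$ has the conditional law of
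\begin{align}\label{Eqn:Conditional}
J_mU_{m+1}+D_m^{1/2}\,\big(\sqrt{d'}\,H\big)\,\Omega^{1/2},
\end{align}
where
\begin{align*}
D_m=\frac1d\,A_m(I-P')A_m^T,\qquad \Omega=\frac d{d'}\,V^T(I-P)V,
\end{align*}
and $H$ is the upper left $n\times s'$ block of an independent Haar matrix of order $d'$. Note that $J_m$ and $D_m$ are functions of $(A_m,B_m)$. We show that $\sqrt{d'}H\Omega^{1/2}$ can be replaced by a standard Gaussian matrix $Z$.

We use two bounds. Pinsker's inequality gives $\TV(\mathcal N(0,M),\mathcal N(0,I))\le2\|M-I\|_F$. By \cite{df1987}, the first $n$ coordinates of a uniform point on the sphere of radius $\sqrt{d''}$ in $\R^{d''}$ are within $2(n+3)/(d''-n-3)$ of $\mathcal N(0,I_n)$ in total variation, provided $n\le d''-4$.

Let $H_{<i}$ consist of the first $i-1$ columns of $H$. Given $H_{<i}$, column $i$ is distributed as $(I-H_{<i}H_{<i}^T)^{1/2}$ times the first $n$ coordinates of a uniform unit vector in dimension $d'-i+1$. Moreover, $\E\|H_{<i}H_{<i}^T\|_F\le\E\|H_{<i}\|_F^2\le sn/d'$. Applying the two bounds column by column gives
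\begin{align*}
\TV(\sqrt{d'}H,\,Z)\le\min\{1,\,Cs^2n/d\}\le Cs\sqrt{n/d}.
\end{align*}

Next, $P$ is a uniformly distributed projection independent of $V$. Given $V$, the matrix $\Omega$ has mean $V^TV$, and its entries have variance at most $C/d$. Columns of $V$ that come from the same $\Phi_\ell$ are orthonormal. The inner product of two columns from different $\Phi_\ell$ has second moment $1/d$. Therefore $\E\|\Omega-I\|_F\le Cs/\sqrt d$. Replacing $Z\Omega^{1/2}$ by $Z$ costs on average at most $2\sqrt n\,\E\|\Omega-I\|_F\le Cs\sqrt{n/d}$.

Now define a second process on the same $\mathcal G$, by $\widetilde U_L=A_L\Phi_L$ and
\begin{align*}
\widetilde U_m=\big[\,A_m\Phi_m,\ \ J_m\widetilde U_{m+1}+D_m^{1/2}Z_m\,\big],
\end{align*}
with independent standard Gaussian matrices $Z_m$. In both processes, the conditional law of $(A_m,B_m)$ given the past is the same function of $A_{m+1}$. By \eqref{Eqn:Conditional} and convexity of total variation, the conditional law of $U_m$ given $(A_m,B_m)$ and $(A_\ell,B_\ell,U_\ell)_{\ell>m}$ is on average within $Cs\sqrt{n/d}$ of the transition kernel of the second process. Summing over $m$ bounds the distance between the two joint laws by $CLs\sqrt{n/d}$.

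Unrolling the recursion shows that the columns of $\widetilde U_m$ belonging to $\Phi_\ell$ equal $J_m\cdots J_{\ell-1}A_\ell\Phi_\ell+\Xi_{m,\ell}$, where $\Xi_{m,\ell}$ is a function of $\mathcal G$ and the Gaussian matrices $Z_1,\ldots,Z_{L-1}$ alone. \qed

\section{Discussion}\label{Sec:Discussion}
We have characterized the sample sizes at which the distribution of bounded regression coefficients can be estimated under an arbitrary unknown, well-conditioned Gaussian design. No prior on the coefficients or on the covariance is needed when $p$ is proportional to $n$, or somewhat larger. For larger $p/n$, ignorance of the covariance changes the minimax rate from $\log(p/n)/\log p$ to $\log\log(p/n)/\log\log p$.

Our bounds do not determine the exact rate when $p/n$ is below a power of $\log p$. In particular, for $n\le p=O(n)$ we know only that $\Risk_W$ lies between $c\log\log p/\log p$ and $C(\log p)^{-c'}$. Whether the Haar-averaged rate of \cite{yan2026} can be attained uniformly in this regime remains open. The moment thresholds in Theorem~\ref{Thm:Moments} are located in order of magnitude only. It would also be useful to treat non-Gaussian designs and unbounded coefficients, and to adapt to $\kappa$.

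\end{document}
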